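\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\UU}{\mathbb U}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A semiflow of weak solutions to the complete Euler system}
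\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a semiflow for the complete Euler system can be selected among weak
solutions, with no oscillation or concentration defect. This holds in every smooth
bounded domain of dimension $N\ge2$, for every adiabatic exponent, and for all data with
finite energy, positive mass and specific entropy bounded below. In particular, all such
data admit a global weak solution that conserves the total energy and satisfies the
entropy inequality. The semiflow is Borel measurable and maximizes the discounted total
entropy up to an arbitrarily small error. Each trajectory is the only weak solution up to
a branching time. Afterwards it is locally bounded and satisfies the local energy balance.
Examples show that the local energy balance cannot be required from the start, and that
measurability cannot be replaced by continuity.
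\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The density $\vr$, the momentum $m$ and the entropy $S=\vr s$ of an inviscid polytropic
gas obey the \emph{complete Euler system}
\begin{gather}
\partial_t\vr+\Div m=0,\qquad
\partial_tm+\Div\Big(\frac{m\otimes m}{\vr}\Big)+\nabla p=0,\label{euler}\\
\partial_t\mathsf E+\Div\Big[(\mathsf E+p)\frac m\vr\Big]=0,\label{energy}
\end{gather}
where
\[
p=\vr^\gamma\exp\Big(\frac{S}{c_v\vr}\Big),\qquad
\mathsf E=\frac{|m|^2}{2\vr}+c_vp,\qquad c_v=\frac1{\gamma-1},\qquad\gamma>1.
\]
The Second law of thermodynamics is expressed by
\begin{equation}\label{entropy}
\partial_tS+\Div\Big(S\frac m\vr\Big)\ge0.
\end{equation}
The gas fills a bounded connected domain $\Omega\subset\R^N$, $N\ge2$, of class
$C^\infty$, with outer normal $n$, and $m\cdot n=0$ on $\partial\Omega$. We consider
states with $s\ge s_0$ for a fixed constant $s_0$. After shifting the entropy and
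rescaling the density, we may take $s_0=0$.

\subsection{Admissibility criteria and existence}

Breit, Feireisl and Hofmanov\'a \cite[Theorem 4.1]{BFH} constructed a Borel measurable
semiflow of \emph{dissipative solutions} with maximal entropy production. Dissipative
solutions are expected values of measure--valued solutions. They satisfy
\eqref{euler} and \eqref{entropy} only up to defects, and \eqref{energy} is replaced by
conservation of the total energy, defects included.

Later work has aimed at removing the defects. Feireisl and Luk\'a\v cov\'a-Medvid'ov\'a
\cite{FL} shortened the selection to two steps and showed that the energy defect of the
selected solution tends to zero as $t\to\infty$. Dissipative solutions that satisfy
Dafermos' criterion have no defect \cite{FJL,FLY}, but it is conjectured that they may
fail to exist for generic data \cite{CFKM}.

Convex integration, introduced to this subject by De Lellis and Sz\'ekelyhidi \cite{DS},
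yields solutions without defects for particular data. For the complete system we refer to
\cite{FKKM} and, for a dense set of data and short times, to \cite{CF}. For the isentropic
system on the torus, global solutions for a dense set of data were obtained by Chen,
Vasseur and Yu \cite{CVY} and, with the local energy inequality and $\gamma\le1+2/N$, by
Boutros and Markfelder \cite{BM}.

The closest result for arbitrary data is due to Demmel and Wiedemann \cite{DW}. They
proved that the \emph{incompressible} Euler system on the torus has an energy admissible
weak solution for every $L^2$ datum, and they left domains with boundary open. We are not
aware of a corresponding result for the compressible system in several dimensions.

\subsection{Semiflow solutions}

We use the phase space of \cite{BFH}, without the states of zero mass. Our main result,
Theorem \ref{main}, provides a Borel measurable semiflow with the following properties.
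\begin{itemize}
\item \emph{No defects.} Every trajectory satisfies \eqref{euler} and \eqref{entropy} in
the sense of distributions and conserves the total energy.
\item \emph{Uniqueness up to a branching time.} To each datum belongs a time
$T\in[0,\infty]$ up to which the trajectory is the only weak solution.
\item \emph{Local energy balance.} After the time $T$ the trajectory is locally bounded,
free of vacuum and strongly continuous, and it satisfies \eqref{energy}.
\item \emph{Almost maximal entropy production.} The trajectory maximizes
$\int_0^\infty e^{-t}\int_\Omega S\dx\dt$ up to a prescribed $\ep>0$.
\end{itemize}
We also show that on a convex domain every dissipative solution is a limit of weak
solutions with the same data (Theorem \ref{density}). Two features of \cite{BFH} are not
retained: the case $N=1$, and exact maximality of the entropy production.

\subsection{Selection procedure}

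Section \ref{sR} introduces a convex class of relaxed solutions. In Section \ref{sB} we
show that these coincide until one of them develops a defect, and that from then on there
is a relaxed solution with room to spare in all constraints. It is made smooth in Section
\ref{sS} and turned into a weak solution in Section \ref{sC}.

Smoothed dissipative solutions serve as subsolutions in \cite{SW,CVY,BM}. The device of
gaining energy by restarting a solution and averaging, followed by a time dependent
mollification, is that of \cite{DW}. The energy flux is an unknown of the convex
integration in \cite{GK,M,BM}. Three further ingredients are needed here. The force
exerted by the wall is carried into the domain by a small positive stress. The pressure
defect is realized by oscillations of the entropy at fixed pressure, which removes any
restriction on $\gamma$. Finally, since weak solutions do not form a compact set, Krylov's
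procedure used in \cite{BFH} is unavailable. In Section \ref{sF} we instead encode the
initial state in the values of the entropy, so that the constructed trajectories never
meet. Section \ref{sD} discusses optimality.

\section{Relaxed solutions}\label{sR}

We write $d$ for the distance to $\partial\Omega$. We fix $d_0>0$ such that $d$ is smooth
in the collar $\{x\in\Ob: d\le d_0\}$, and $\nu\in C_c^\infty(\R^N;\R^N)$ with
$\nu=-\nabla d$ there. The symbol $\Delta_{\rm N}^{-1}$ denotes the inverse Neumann
Laplacian on functions of zero mean. With $c_p=c_v+1$ and $\theta(s)=\exp(s/c_p)$ we have
$p=(\vr\theta(s))^\gamma$.

\subsection{Phase space}

We set $\mathsf E=0$ at $(\vr,m,S)=0$ and $\mathsf E=\infty$ at all other points with
$\vr=0$. On $\{\vr,S\ge0\}$ the function $\mathsf E$ is convex and lower semicontinuous,
and it is strictly convex where finite, cf.\ \cite[Lemma 3.1]{BFH}. The phase space is
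\[
\D=\Big\{U=(\vr,m,S,E)\ \Big|\ \vr,S\ge0,\ \int_\Omega\vr\dx>0,\
\E(U):=\int_\Omega\mathsf E(\vr,m,S)\dx\le E\Big\}.
\]
It is a Borel subset of $X=W^{k,2}(\Omega;\R^{N+2})^*\times\R$, where $k>N/2+2$ is fixed.
Convergence in $\D$ means convergence of $E$ and weak $L^1$ convergence of $(\vr,m,S)$.

\subsection{Weak and relaxed solutions}

\begin{Definition}[Weak solution]
A \emph{weak solution} with data $U_0=(\vr_0,m_0,S_0,E)\in\D$ is a left--continuous map
$U=(\vr,m,S,E):[0,\infty)\to\D$ such that $U(0)=U_0$, $\E(U(t))=E$ for a.a.\ $t$, and
\begin{align*}
\int_0^\infty\!\!\int_\Omega\big[\vr\partial_t\phi+m\cdot\nabla\phi\big]\dx\dt
&=-\int_\Omega\vr_0\phi(0)\dx,\\
\int_0^\infty\!\!\int_\Omega\Big[m\cdot\partial_t\varphi+
\Big(\frac{m\otimes m}\vr+p\I\Big):\nabla\varphi\Big]\dx\dt
&=-\int_\Omega m_0\cdot\varphi(0)\dx,\\
\int_0^\infty\!\!\int_\Omega\Big[S\partial_t\phi+S\frac m\vr\cdot\nabla\phi\Big]\dx\dt
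&\le-\int_\Omega S_0\phi(0)\dx
\end{align*}
for all $\phi,\varphi\in C^1_c([0,\infty)\times\Ob)$ with $\phi\ge0$ and
$\varphi\cdot n|_{\partial\Omega}=0$.

It is an \emph{entropy solution on $(T,\infty)$} if, in addition, $\vr$, $1/\vr$, $m$, $S$
belong to $L^\infty_{\rm loc}((T,\infty);L^\infty(\Omega))\cap C((T,\infty);L^2(\Omega))$
and \eqref{energy} holds against all test functions in $C^1_c((T,\infty)\times\Ob)$.
\end{Definition}

A weak solution is thus a dissipative solution in the sense of
\cite[Definitions 3.2, 3.4]{BFH} whose Young measure is a Dirac mass and whose
concentration defects vanish.

Let $\C$ be the closed convex cone generated by the vectors
\[
\mu(v,s)=\big(1,\ v,\ v\otimes v,\ s,\ sv,\ \theta(s)\big),\qquad v\in\R^N,\ s\ge0.
\]
We write its elements as $Y=(\vr,m,K,S,J,Z)$. Letting $|v|\to\infty$ or $s\to\infty$
shows that $\C$ contains $(0,0,R,0,0,r)$ whenever $R\ge0$, $r\ge0$. For $u\in\R^N$ put
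$K^u=K-m\otimes u-u\otimes m+\vr u\otimes u$. The inequalities of Jensen and
Cauchy--Schwarz give, on $\C$,
\begin{equation}\label{cone}
\begin{gathered}
0\le\vr\le Z,\qquad0\le S\le c_pZ,\qquad p(\vr,S)\le Z^\gamma,\qquad K^u\ge0,\\
|m-\vr u|^2\le\vr\tr K^u,\qquad|J-Su|^2\le CZ\tr K^u.
\end{gathered}
\end{equation}

\begin{Definition}[Relaxed solution]
A \emph{relaxed solution} with data $U_0\in\D$ is a triple $y=(Y,P,W)$. Here $Y(t)$ and
$P(t)$, $t>0$, are weakly measurable families of measures on $\Ob$ with values in $\C$
and $[0,\infty)$, and $W\ge0$ is a Radon measure on $[0,\infty)\times\partial\Omega$. We
require that, for a.a.\ $t$,
\[
Z\in L^\gamma(\Omega),\qquad P\ge Z^\gamma\dx,\qquad
e_y(t):=\int_{\Ob}\dd\big(\tfrac12\tr K+c_vP\big)\le E,
\]
and that, with $A=K+P\I$ and all quantities extended by zero to $\R\times\R^N$,
\begin{equation}\label{relax}
\partial_t\vr+\Div m=\vr_0\delta_{t=0},\quad
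\partial_tS+\Div J\ge S_0\delta_{t=0},\quad
\partial_tm+\Div A=m_0\delta_{t=0}-\nu W.
\end{equation}
The set of these solutions is denoted by $\U[U_0]$.
\end{Definition}

The sign of $W$ says that the wall can only push.

\begin{Lemma}\label{wall}
Every weak solution is a relaxed solution. If $\Omega$ is convex, so is every dissipative
solution in the sense of \cite{BFH} with data in $\D$.
\end{Lemma}

\begin{proof}
Take for $Y$ and $P$ the expected values of $\vr\mu(m/\vr,S/\vr)$ and $p$, and add the
concentration parts of the momentum flux to $K$ and $P$. Only $W$ has to be found. The
functional
\[
L(\varphi)=\iint(m\cdot\partial_t\varphi+A:\nabla\varphi)+\int_\Omega m_0\cdot\varphi(0)\dx
\]
depends only on $g=\varphi\cdot n|_{\partial\Omega}$. We must show that $L\ge0$ if
$g\ge0$. Extend $g$ constantly along normals and take $\varphi=\beta(d/\eta)g\nu$, where
$\beta$ is non--increasing, $\beta(0)=1$, $\beta'(0)<0$ and $\beta=0$ on $[1,\infty)$.
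As $\eta\to0$,
\[
L=\frac1\eta\iint|\beta'(d/\eta)|\,g\,A:\nu\otimes\nu
+\int\!\!\int_{\partial\Omega}A:\nabla(g\nu)+o(1).
\]
The first term is non--negative. The second vanishes for a weak solution. In general, the
first term stays bounded, which forces $A\nu=0$ for the part of $A\ge0$ carried by
$\partial\Omega$. The second term is then the integral of $gA:\nabla\nu$, and
$\nabla\nu\ge0$ on the boundary of a convex domain.
\end{proof}

\subsection{Sequential stability}

Let $y\in\U[U_0]$. By \eqref{cone}, the functions $\vr,S$ are bounded in
$L^\infty_tL^\gamma_x$ and $m,J$ in $L^\infty_tL^{2\gamma/(\gamma+1)}_x$. Testing
\eqref{relax} with $\nu$ and with $1$ gives
\begin{equation}\label{BV}
W([t,t+1]\times\partial\Omega)+{\rm Var}_{[t,t+1]}\big((\vr,m,S);X\big)\le C(E).
\end{equation}
A jump of $m$ would be a function carried by $\partial\Omega$, so $\vr$ and $m$ are weakly
continuous. We define the state, the total entropy and the energy defect by
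\[
U_y(t)=(\vr(t),m(t),S(t-),E),\qquad\sigma_y(t)=\int_\Omega S(t-)\dx,\qquad
\mathfrak d_y(t)=E-\E(U_y(t)),
\]
with $S(0-)=S_0$. The function $\sigma_y$ is non--decreasing and
$0\le\sigma_y\le C(1+E)$. By \eqref{cone} we have $\E(U_y)\le e_y$ a.e., so that
$U_y(t)\in\D$ for all $t$ by lower semicontinuity. Moreover, at a.a.\ times,
\begin{equation}\label{pure}
\mathfrak d_y(t)=0\quad\Longrightarrow\quad P=p,\quad K=\frac{m\otimes m}\vr,\quad
J=S\frac m\vr.
\end{equation}

Relaxed solutions are endowed with the vague topology of measures in space--time. For
bounded $E$ they lie in a compact metrizable set.

\begin{Lemma}\label{stab}
The set $\U[U_0]$ is convex. If $y\in\U[U_0]$, then $y(t+\cdot)\in\U[U_y(t)]$, and $y$ may
be continued after the time $t$ by any element of $\U[U_y(t)]$. If $U_0^j\to U_0$ in $\D$
and $y^j\in\U[U_0^j]$, then a subsequence converges to some $y\in\U[U_0]$, and
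$U_{y^j}\to U_y$ in $L^1_{\rm loc}([0,\infty);X)$.
\end{Lemma}

\begin{proof}
The relations \eqref{relax} are linear and can be cut and glued at any time. The other
constraints are convex and stable under weak convergence. The convergence of the states
follows from \eqref{BV} and the compactness of $L^q(\Omega)\subset W^{k,2}(\Omega)^*$.
\end{proof}

We shall use the Arsenin--Kunugui theorem \cite[Theorem 18.18]{K}: a Borel set with
compact sections in a product of Polish spaces has a Borel projection and a Borel
selector. It is applied separately on each of the sets $\{j-1<E\le j\}$.

\subsection{Existence of relaxed solutions}

\begin{Proposition}\label{exist}
Let $U_0\in\D$ and $a\ge1$, and suppose that
$E_a:=\int_\Omega\big[\frac{|m_0|^2}{2\vr_0}+ac_vp(\vr_0,S_0)\big]\dx\le E$. Then there
is $y\in\U[U_0]$ with $P\ge aZ^\gamma$, $e_y\le E_a$ and $\sigma_y$ constant.
\end{Proposition}

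\begin{proof}
Replace the data by their averages over the dyadic cubes of generation $j$ whose closure
lies in $\Omega$, and by zero elsewhere. This does not increase $E_a$. Let $G$ be the
union of the closed cubes of positive density, and let $X_j$ be the space of polynomial
vector fields of degree at most $j$. Take a smooth $\tilde d>0$ in $\Omega$, equal to $d$
in the collar. Put $V=\kappa\tilde d^{-N-1}$, with $0<\kappa\le1/j$ so small that
$\int\vr_0V\le1/j$.

We seek $u(t)\in X_j$ as follows. The quantities $\vr$, $S$ and $Z=\vr\theta(S/\vr)$ are
the push--forwards of their initial values under the flow $\Xi$ of $u$, and
\[
\frac{\rm d}{{\rm d}t}\int_\Omega\vr u\cdot\varphi\dx=\int_\Omega
\big[(\vr u\otimes u+aZ^\gamma\I):\nabla\varphi-\vr\nabla V\cdot\varphi\big]\dx
\qquad(\varphi\in X_j),
\]
with $\int\vr_0u(0)\cdot\varphi=\int m_0\cdot\varphi$. This is an ordinary differential
equation for $(\Xi,u)\in C^1(G)\times X_j$. It is locally Lipschitz as long as
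$\Xi(G)\subset\Omega$ and $\det\nabla\Xi>0$. Taking $\varphi=u$ shows that
\[
\int_\Omega\big[\tfrac12\vr|u|^2+ac_vZ^\gamma+\vr V\big]\dx
\]
is constant and at most $E_a+1/j$.

Densities of given mass and bounded $L^\gamma$ norm form a weakly compact set, and a
non--zero polynomial vanishes only on a null set. Hence
$\int\vr|\varphi|^2\ge c\|\varphi\|^2$ on $X_j$, and $u$ stays bounded. On bounded time
intervals $\Xi$ is therefore Lipschitz on each cube. If $\Xi(G)$ came within a distance
$\eta$ of $\partial\Omega$, we would get $\int\vr V\ge c\eta^N\eta^{-N-1}$. Thus the
solution is global.

Set $Y=\vr\mu(u,S/\vr)$ and $P=aZ^\gamma$. We have $\vr\nabla V=W_j\nu+O(\kappa)\vr$,
where $W_j\ge0$ is supported in the collar and tends to zero away from $\partial\Omega$.
Testing with a fixed polynomial field such that $\varphi\cdot\nu\ge1/2$ in the collar
bounds $W_j$ in $L^1$, locally in time. Polynomials are dense in $C^1(\Ob)$, so any vague
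limit as $j\to\infty$ is the desired solution.
\end{proof}

\section{Branching time}\label{sB}

\subsection{The interval of uniqueness}

The \emph{branching time} of $U_0\in\D$ is
\[
T(U_0)=\sup\big\{\tau\ge0\ \big|\ \mathfrak d_y=0\text{ a.e.\ in }(0,\tau)
\text{ for all }y\in\U[U_0]\big\}.
\]
We write $\mathcal B=\{U_0\in\D\mid T(U_0)=0\}$.

\begin{Lemma}\label{branch}
The function $T$ is Borel. All $y\in\U[U_0]$ have the same state $U_y(t)$ at every finite
$t\le T(U_0)$, and $T(U_y(t))=T(U_0)-t$. On $(0,T(U_0))$ they are weak solutions with
constant total entropy.
\end{Lemma}

\begin{proof}
By Lemma \ref{stab}, the function $U_0\mapsto\max_{\U[U_0]}\int_0^\tau\mathfrak d_y\dt$ is
upper semicontinuous, and $\{T\ge\tau\}$ is its zero set. Two relaxed solutions and their
midpoint all have energy $E$ at a.a.\ $t<T(U_0)$. Strict convexity and left continuity
show that their states coincide. By Lemma \ref{stab}, $\U[U_y(t)]$ then consists exactly
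of the shifts of elements of $\U[U_0]$, which gives the formula for $T$. The last claim
follows from \eqref{pure} and from Proposition \ref{exist} with $a=1$.
\end{proof}

\subsection{Strict solutions}

\begin{Definition}[Strict solution]
A relaxed solution is \emph{$\delta$--strict} at the time $t$ if
\[
e_y(t)\le E-\delta,\qquad P\ge(1+\delta)Z^\gamma\dx,\qquad
Y-\delta\mu(0,1)\dx\ \text{ has values in }\C.
\]
It is \emph{strict} if $\sigma_y$ is strictly increasing and, on each compact interval in
$(0,\infty)$, it is $\delta$--strict a.e.\ for some $\delta>0$.
\end{Definition}

Let $\delta>0$ and $\kappa\in(0,1)$. By strict convexity and homogeneity there is
$\delta'>0$ with
\[
(1+\delta')(\kappa Z_1+(1-\kappa)Z_2)^\gamma\le\kappa(1+\delta)Z_1^\gamma+(1-\kappa)Z_2^\gamma
\qquad(Z_1,Z_2\ge0).
\]
Hence strictness survives averaging, with positive weight, with any other element of
$\U[U_0]$.

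\begin{Lemma}\label{room}
Suppose that $\E(U_0)<E$. Then there is $y\in\U[U_0]$ with $\sigma_y(0+)>\sigma_y(0)$ such
that, for each $\tau>0$, it is $\delta$--strict a.e.\ in $(\tau,\infty)$ for some
$\delta>0$.
\end{Lemma}

\begin{proof}
Fix $a>1$ with $E_a<E$, and a set $G$ of positive measure on which $\vr_0$, $1/\vr_0$,
$m_0$, $S_0$ are bounded. For small $\kappa>0$, Proposition \ref{exist} gives a solution
$y_1$ with data $(\vr_0-\kappa1_G,m_0,S_0)$, with $P_1\ge aZ_1^\gamma$ and with energy at
most $E_a+C\kappa$.

We spread the removed mass over $\Omega$. Let $\beta(t)=t^2/(1+t^2)$ and
$g=\Delta_{\rm N}^{-1}(1_G-|G|/|\Omega|)\in C^1(\Ob)$, and put
\[
\vr_2=\kappa\Big[(1-\beta)1_G+\beta\frac{|G|}{|\Omega|}\Big],\quad
m_2=\kappa\beta'\nabla g,\quad K_2=\kappa(L-\beta''g)\I,\quad P_2=\kappa.
\]
Since $\beta'^2/\beta$ is bounded, $|m_2|^2/\vr_2\le C\kappa$. For $L$ large, independent
of $\kappa$, the matrix $R_2=K_2-2m_2\otimes m_2/\vr_2$ is therefore non--negative. Define
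\[
Y_2=\tfrac12\vr_2\,\mu(0,1)+\tfrac12\vr_2\,\mu(2m_2/\vr_2,1)+(0,0,R_2,0,0,0).
\]
Then \eqref{relax} holds with data $(\kappa1_G,0,\kappa1_G)$ and with
$W_2=\kappa(L+1-\beta''g)\ge0$ on $\partial\Omega$. As $Z_2\le C\kappa$ and $\gamma>1$, we
have for small $\kappa$
\[
\sqrt a\,(Z_1+Z_2)^\gamma\le aZ_1^\gamma+C(a)Z_2^\gamma\le P_1+P_2.
\]
The sum $y=y_1+y_2$ has energy at most $E_a+C\kappa<E$, and its entropy jumps by
$\kappa1_G$ at $t=0$. The first term of $Y_2$ provides the third condition of strictness.
\end{proof}

\begin{Proposition}\label{strict}
For every $U_0\in\mathcal B$ there is a strict $y^*\in\U[U_0]$, which is a Borel function
of $U_0$.
\end{Proposition}

\begin{proof}
Let $q>0$ be rational. Some relaxed solution has a positive defect at a time $t_0<q$.
Continue it after $t_0$ by Proposition \ref{exist} with $a=1$, so that the defect is
positive at the time $q$. Continue it after $q$ by Lemma \ref{room}. For some integer $j$,
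the result is $1/j$--strict a.e.\ in $(2q,\infty)$ and satisfies
$\sigma_y(q+)-\sigma_y(q)\ge1/j$.

For fixed $j$ these conditions are closed. Take the least possible $j$ and a Borel
selector $y_q$. If $(q_i)_{i\ge1}$ enumerates the positive rationals, then
$y^*=\sum_i2^{-i}y_{q_i}$ is strict.
\end{proof}

\section{Regularization}\label{sS}

\subsection{Absorbing forces}

Let $\mathcal R$ be the finite dimensional, possibly trivial, space of infinitesimal rigid
motions tangent to $\partial\Omega$. Let $\Pi$ be the $L^2$ projection onto $\mathcal R$.
We call a symmetric tensor field $F$ \emph{frictionless} if $Fn$ is parallel to $n$ on
$\partial\Omega$. In that case $\Pi\Div F=0$.

Conversely, let $G\in C^\infty(\Ob;\R^N)$ with $\Pi G=0$. Minimize
$\int\frac12|\nabla^{\rm sym}v|^2+G\cdot v$ over tangential fields $v\perp\mathcal R$.
Korn's inequality and elliptic regularity \cite{ADN} show that $F=\nabla^{\rm sym}v$ is
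smooth on $\Ob$, frictionless and linear in $G$, with
\begin{equation}\label{lame}
\Div F=G,\qquad\|F\|_{L^\infty}\le C\|G\|_{L^{2N}}.
\end{equation}

Forces that are small only in $L^1$ need a stress with a sign. We build it from compressed
bars, as in the theory of trusses, cf.\ \cite{BGS}.

\begin{Lemma}\label{strut}
Let $g\in C_c^\infty(\Omega;\R^N)$ and $g_0,w\in C_c^\infty(\Omega)$, with $|g|\le g_0$,
$w\ge0$ and $\supp w\subset\{d<d_0\}$. There is a frictionless $R\in C^\infty(\Ob)$,
$R\ge0$, depending linearly on $(g,g_0,w)$, such that
\[
\|R\|_{L^1}+\|\Div R-g-w\nu\|_{L^\infty}\le C\big(\|g_0\|_{L^1}+\|d\,w\|_{L^1}\big).
\]
\end{Lemma}

\begin{proof}
We first treat $w\nu$. In the collar use coordinates $(x',d)\in\partial\Omega\times[0,d_0]$
with Jacobian $\mathcal J$, and put $h=\mathcal J^{-1}\int_d^{d_0}\mathcal Jw\ge0$. Then
$\Div(h\nu)=w$ and $\int h=\int d\,w$. Since $(\nu\cdot\nabla)\nu=0$, we get
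$\Div(h\nu\otimes\nu)=w\nu$.

Next, let $k\ge0$ be a smooth radial bump of mass one on a closed ball $B$ with centre
$z_B$. Let $0\le f\in C_c^\infty(\Omega)$, and suppose that $[x,x+z]\subset\Omega$ for all
$x\in\supp f$, $z\in B$. Then
\[
R_f(x)=\int\!\!\int_0^1k(z)f(x-\tau z)\,z\otimes z\dd\tau\dd z
\]
is non--negative and compactly supported in $\Omega$, and $\Div R_f=fz_B-(zk)*f$. Both
$\|R_f\|_{L^1}$ and $\|(zk)*f\|_{L^\infty}$ are at most $C\|f\|_{L^1}$.

By a fixed partition of unity on $\Ob$, we may assume that $g$ and $g_0$ are supported in
a small patch. In an interior patch, use small balls centred at $\pm re_i$, with $r$ small
and $f=(g_0\pm g_i)/(2r)$. In a boundary patch, choose a basis $z_1,\dots,z_N$ of short
inward pointing vectors such that $-\nu$ lies in the interior of their positive cone on
the closure of the patch. For a large constant $L$,
\[
g=\sum_if_iz_i+Lg_0\nu\quad\text{with}\quad0\le f_i\le Cg_0.
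\]
Apply the second construction to each $f_iz_i$ and the first to $Lg_0\nu$.
\end{proof}

\subsection{Smooth subsolutions}

Fix a smooth partition of unity $(\zeta_i)_{i\in\mathbb Z}$ on $(0,\infty)$, with
$\zeta_i>0$ exactly on $I_i=(2^{i-1},2^{i+1})$.

\begin{Proposition}\label{smooth}
Let $y\in\U[U_0]$ be strict, and let $\ep_l>0$, $l=0,1,\dots$, be given. There is
$\hat Y\in C^\infty((0,\infty)\times\Ob)$ with the following properties, where
$\hat U=(\hat\vr,\hat m,\hat S,E)$.
\begin{enumerate}
\item[(i)] In $(0,\infty)\times\Omega$,
\[
\partial_t\hat\vr+\Div\hat m=0,\qquad\partial_t\hat m+\Div\hat K+\nabla\hat Z^\gamma=0,
\qquad\partial_t\hat S+\Div\hat J\ge0.
\]
The fields $\hat m,\hat J$ are tangent to $\partial\Omega$, $\hat K$ is frictionless, and
$\int_\Omega(\frac12\tr\hat K+c_v\hat Z^\gamma)\dx=E$.
\item[(ii)] At each point, $\hat Y=Y'+b\mu(v_0,1)+(0,0,R_0,0,0,r_0)$ for some $Y'\in\C$,
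$v_0\in\R^N$, $b>0$, $r_0>0$ and a positive definite $R_0$.
\item[(iii)] The function $\int_\Omega\hat S\dx$ is strictly increasing,
$\hat U(t)\to U_y(0+)$ in $X$ as $t\to0$, and $\int_l^{l+1}\|\hat U-U_y\|_X\dt\le\ep_l$.
\end{enumerate}
The field $\hat Y$ can be taken as a Borel function of $(U_0,y,(\ep_l))$.
\end{Proposition}

\begin{proof}
Choose a smooth $\delta(t)\in(0,1]$ such that $y$ is $\delta(t)$--strict a.e.\ in
$[t/2,2t]$. Put $c_0=[4|\Omega|(N/2+c_v)]^{-1}$, and choose a smooth
$b(t)\in(0,\delta(t)]$ with
\begin{equation}\label{bsmall}
(Z+b\theta(1))^\gamma<(1+\delta/4)Z^\gamma+c_0\delta\qquad\text{for all }Z\ge0.
\end{equation}
We shall use two more smooth positive functions, $\lambda(t)$ and $\ell(t)$. We write
$o(1)$ for a quantity that can be bounded by any prescribed positive continuous function
on $(0,\infty)$, by making $\lambda,\lambda',\lambda''$ and afterwards $\ell,\ell',\ell''$
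small pointwise in $t$. All such bounds depend only on $\Omega,\gamma,E,\delta,b$ and, when
$\ell$ is chosen, on $\lambda$.

The substitution $v\mapsto Bv+c$ induces a linear map $T_{B,c}$ of $\C$ into itself. It
fixes $\vr,S,Z$, and it sends $m$, $J$, $K$ to
\[
Bm+\vr c,\qquad BJ+Sc,\qquad BKB^T+Bm\otimes c+c\otimes Bm+\vr c\otimes c.
\]

\emph{Step 1: smoothing in time.} For $|a|\le1$ let $\tau_a(t)=t+a\lambda(t)\in[t/2,2t]$.
The pair $T_{\tau_a'\I,0}Y(\tau_a)$, $\tau_a'^2P(\tau_a)$ satisfies \eqref{relax} for
$t>0$, with a non--negative wall force and the additional force $\tau_a''m(\tau_a)$.
Average over $a$ against a smooth probability density supported in $(-1,1)$, and denote
the result again by $(Y,P,W)$. Substituting $\tau=\tau_a(t)$ in the integral shows that it
is a smooth measure--valued function of $t$. By \eqref{BV} and Jensen's inequality,
\[
\partial_tm+\Div A=-\nu W+F_0,\qquad\|F_0(t)\|_{L^1}=o(1),\qquad\|W(t)\|\le C/\lambda(t).
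\]
Moreover, the energy is at most $E-\delta/2$, $P\ge(1+\delta/2)Z^\gamma$, and
$Y_1:=Y-b\mu(0,1)1_\Omega$ has values in $\C$. The total entropy is still strictly
increasing.

\emph{Step 2: smoothing in space.} For $|\xi|\le1/2$ put
\[
\Phi_\xi(t,x)=x-\ell(t)(\nu(x)+\xi),\qquad B=\nabla\Phi_\xi,\qquad c=\partial_t\Phi_\xi.
\]
These diffeomorphisms map $\Ob$ into $\Omega\cap\{d\ge\ell/4\}$. Let $\omega$ be a smooth
probability density supported in $\{|\xi|<1/2\}$. For a measure $f$ on $\Ob$, which may
depend smoothly on $(t,\xi)$, define $[f]=\int\omega(\xi)(\Phi_\xi)_\#f\dd\xi$. Its density
at $x$ is $\ell^{-N}\int\omega(\xi)f(\mathrm dx')$ with $\xi=(x'-x)/\ell-\nu(x')$. So $[f]$
is smooth in $(t,x)$ and has compact support in $\Omega$.

Let $P'=(1-C\ell)[P]$, with $C$ so large that $BB^T\ge(1-C\ell)\I$. Let $Y'\in\C$ be
$[T_{B,c}Y_1]$ with the non--negative matrix $[BB^TP]-P'\I$ added to its component $K$.
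(Primes on fields are labels, not derivatives.) Since $\det B=1+O(\ell)$, Jensen's
inequality gives
\begin{equation}\label{Pprime}
P'\ge(1+\delta/4)Z'^\gamma,\qquad\int_\Omega(\tfrac12\tr K'+c_vP')\dx\le E-\delta/2+o(1).
\end{equation}

A balance law $\partial_tf+\Div j=g$ is transformed by $\Phi_\xi$ into the balance law
with density $\Phi_\#f$, flux $\Phi_\#(Bj+fc)$ and source $\Phi_\#g$. Applied to $\vr_1$
and $S_1$, this gives
\[
\partial_t\vr'+\Div m'=-b'[1_\Omega],\qquad\partial_tS'+\Div J'\ge-b'[1_\Omega].
\]
The density $Bm+\vr_1c$ has the flux $BA+c\otimes m$ and the source $-B\nu W+G_0$, where
\[
G_0=BF_0+\nabla^2\Phi_\xi:A+2(\partial_tB)m+\vr_1\partial_tc-b'c\,1_\Omega
\]
has total variation $o(1)$. The function $[W]\ge0$ is supported in $\{d\le2\ell\}$, and
$\|[B\nu W]-[W]\nu\|_{L^1}\le C\ell\|W\|=o(1)$. Hence, with $A'=K'+P'\I$,
\begin{equation}\label{force}
\partial_tm'+\Div A'=-[W]\nu+G,\qquad\|G\|_{L^1}+\|d\,[W]\|_{L^1}=o(1),
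\end{equation}
where $G$ is smooth and supported in $\{d\ge\ell/4\}$.

\emph{Step 3: restoring the background.} Put
\[
q=b'\,\nabla\Delta_{\rm N}^{-1}([1_\Omega]-1)+\Pi(m_0-m'),
\]
and define
\[
\hat\vr=\vr'+b,\qquad\hat m=m'+q,\qquad\hat S=S'+b,\qquad\hat J=J'+q.
\]
The mass and entropy relations in (i) hold, together with their boundary conditions.
Gradients are orthogonal to $\mathcal R$, so $\Pi\hat m=\Pi m_0$. We claim that
\begin{equation}\label{qsmall}
\|q\|_{L^\infty}+\|\partial_tq\|_{L^{2N}}=o(1).
\end{equation}
The function $[1_\Omega]$ is bounded and equals $1+O(\ell)$ outside $\{d\le C\ell\}$.
Moreover, $\partial_t[1_\Omega]=-\Div[c1_\Omega]$ with $[c1_\Omega]=O(|\ell'|)$. The
$L^{2N}$ estimates for the Neumann problem thus settle the first term of $q$. The original
solution conserves $\Pi m$, whence $\Pi(m_0-m')=o(1)$. Finally,
$\partial_t\Pi m'=\Pi(G-[W]\nu)=o(1)$ by \eqref{force}, because
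$|\varphi\cdot\nu|\le Cd$ in the collar for $\varphi\in\mathcal R$.

\emph{Step 4: absorbing the forces.} Apply Lemma \ref{strut} with $g=-G$, $w=[W]$ and
$g_0=\chi(d/\ell)(|G|^2+\ell^2)^{1/2}$. Here $\chi$ is a cut--off that vanishes near $0$
and equals $1$ on $[1/4,\infty)$. We obtain $R\ge0$, smooth in $(t,x)$, with
$\|R\|_{L^1}=o(1)$. By \eqref{force} and \eqref{qsmall}, the field
\[
\partial_t\hat m+\Div(A'+R)
\]
is $o(1)$ in $L^{2N}$, and its projection onto $\mathcal R$ vanishes. By \eqref{lame} it
equals $-\Div F$, with $F$ frictionless and $\|F\|_{L^\infty}=o(1)$. Set
\[
\hat K=K'+R+F+h(t)\I,\qquad\hat Z^\gamma=P'+h(t),
\]
where $h$ is determined by the energy identity in (i). This proves (i).

By \eqref{Pprime} we have $h\ge c_0\delta$. Take $v_0=q/b$. Then
$R_0=R+F+h\I-q\otimes q/b$ is positive definite by \eqref{qsmall}, and
$r_0=\hat Z-Z'-b\theta(1)$ is positive by \eqref{bsmall} and \eqref{Pprime}. This is (ii).

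Steps 2--4 do not change the total entropy, and $\hat U(t)$ differs from the average of
$U_y(\tau_a(t))$ by $o(1)$ in $X$. Together with \eqref{BV}, this gives (iii).

Finally, $\delta,b,\lambda,\ell$ can all be taken of the form $\sum_i\zeta_i/j_i$. The
integers $j_i$ are determined by integer upper bounds for $E$ and $1/\ep_l$, and by the
least integers $k_i$ for which $y$ is $1/k_i$--strict a.e.\ in $[2^{i-2},2^{i+2}]$. These
are Borel functions of the data. For fixed parameters, $\hat Y$ depends continuously on
$(U_0,y)$.
\end{proof}

\section{Convex integration}\label{sC}

\subsection{Decomposition into pure states}

We append two moments $H,Q$ to $Y$, and put
\[
\tilde\mu(v,s)=\big(\mu(v,s),\ \theta(s)v,\ \tfrac12|v|^2v\big).
\]

\begin{Lemma}\label{interior}
Let $\mathcal A$ be dense in $\R^N\times[0,\infty)$, and let $Y$ have the form in
Proposition \ref{smooth}\,{\rm(ii)}. For all $H,Q\in\R^N$, the point $(Y,H,Q)$ lies in the
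interior of the convex cone generated by $\tilde\mu(\mathcal A)$.
\end{Lemma}

\begin{proof}
Otherwise there is a linear functional $L\ne0$ with $L(Y,H,Q)\le0$ and
\[
L\tilde\mu(v,s)=a_0+a_1\cdot v+v\cdot Mv+s(a_2+a_3\cdot v)+\theta(s)(a_4+a_5\cdot v)
+|v|^2a_6\cdot v\ge0
\]
for all $v$ and all $s\ge0$. Letting $|v|\to\infty$ gives $a_6=0$ and $M\ge0$. Letting
$s\to\infty$ gives $a_5=0$ and $a_4\ge0$. Thus $L$ does not involve $H,Q$, and it is
non--negative on $\C$. Therefore
\[
0\ge L(Y)\ge b\,L\mu(v_0,1)+M:R_0+a_4r_0,
\]
so that $M=0$, $a_4=0$ and $L\mu(v_0,1)=0$. Now $L\mu$ is affine in $v$ and non--negative,
so $a_1=a_3=0$. Finally, $a_0+a_2s$ is non--negative for $s\ge0$ and vanishes at $s=1$.
Hence $L=0$, a contradiction.
\end{proof}

Let $\hat Y$ be given by Proposition \ref{smooth}. Put $\hat H=0$ and
$\hat Q=-\nabla\Delta_{\rm N}^{-1}\partial_t(\frac12\tr\hat K+c_v\hat Z^\gamma)$. Then
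$(\hat Y,\hat H,\hat Q)$ solves
\begin{equation}\label{lin}
\begin{gathered}
Z=\hat Z,\qquad\partial_t\vr+\Div m=0,\qquad\partial_tm+\Div K+\nabla\hat Z^\gamma=0,\\
\partial_tS+\Div J\ge0,\qquad
\partial_t(\tfrac12\tr K+c_v\hat Z^\gamma)+\Div(Q+c_p\hat Z^{\gamma-1}H)=0.
\end{gathered}
\end{equation}
These relations are affine in $(Y,H,Q)$. For a \emph{pure state}
$(Y,H,Q)=\vr\tilde\mu(u,s)$ they give $p=\hat Z^\gamma$ and reduce to
\eqref{euler}--\eqref{entropy}.

Fix $\mathfrak c\in\R$ and enumerate the set
\[
\mathcal A=\mathbb Q^N\times\big((\mathfrak c+\mathbb Q)\cap(0,\infty)\big).
\]
For $\alpha=(v_\alpha,s_\alpha)\in\mathcal A$ write $\theta_\alpha=\theta(s_\alpha)$ and
$\tilde\mu_\alpha=\tilde\mu(\alpha)$. By Lemma \ref{interior} and compactness, there is a
shortest finite initial segment $\mathcal A_i$ of $\mathcal A$ such that
$(\hat Y,\hat H,\hat Q)$ maps $\overline{I_i}\times\Ob$ into the interior of the cone
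generated by $\tilde\mu(\mathcal A_i)$.

For each point $\tilde Y$ of this interior, the function
$\eta\mapsto\sum_{\mathcal A_i}\exp(\eta\cdot\tilde\mu_\alpha)-\eta\cdot\tilde Y$ is
coercive and has a positive definite Hessian. Its minimizer depends smoothly on $\tilde Y$
and represents $\tilde Y$ with the positive weights $\exp(\eta\cdot\tilde\mu_\alpha)$.
Gluing these weights with the $\zeta_i$, we obtain smooth functions $w_\alpha\ge0$ with
\[
(\hat Y,\hat H,\hat Q)=\sum_\alpha w_\alpha\tilde\mu_\alpha
\]
and
\begin{equation}\label{pattern}
w_\alpha(t,x)>0\quad\Longleftrightarrow\quad t\in I_i\text{ and }\alpha\in\mathcal A_i
\text{ for some }i.
\end{equation}
On a compact time interval only finitely many weights are non--zero. Initial segments are
nested, so any two weights that are positive at the time $t$ belong to a common
$\mathcal A_i$ with $t\in I_i$.

\subsection{Oscillations}

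Two pure states with the same pressure can be joined by a contact discontinuity. This
allows us to exchange their weights.

\begin{Lemma}\label{wave}
Let $\alpha\ne\beta$ belong to $\mathcal A_i$, let $a\in C_c^\infty(I_i\times\Omega)$, and
let $\xi$ be a unit vector orthogonal to $\bar v=v_\alpha-v_\beta$. For $k\in\mathbb N$
there are smooth increments of the weights with indices in $\mathcal A_i$, supported in
$\supp a$, that preserve \eqref{lin} and $\int_\Omega S\dx$. Up to errors $O(1/k)$ in
$L^\infty$, the increments of $\theta_\alpha w_\alpha$ and $\theta_\beta w_\beta$ are
$\pm a\sin(k\xi\cdot(x-v_\alpha t))$, and all the others vanish.
\end{Lemma}

\begin{proof}
Let $\Psi=k^{-4}a\sin(k\xi\cdot(x-v_\alpha t))$ and $\psi=\Delta^2\Psi$. Add
$\psi/\theta_\alpha$ to $w_\alpha$ and $-\psi/\theta_\beta$ to $w_\beta$. This leaves $Z$
and $\int S$ unchanged, and it adds $\psi\bar v$ to $H$.

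Put $D_\alpha=\partial_t+v_\alpha\cdot\nabla$. For $f(v,s)$ equal to $1$, $s$, $v$ or
$\mathsf e:=|v|^2/2$, define
\[
g_f=\frac{f(\alpha)}{\theta_\alpha}D_\alpha\Psi-\frac{f(\beta)}{\theta_\beta}D_\beta\Psi.
\]
Both $D_\alpha$ and $D_\beta$ annihilate the phase, so the derivatives of $g_f$ of order
$j$ are $O(k^{j-4})$. The errors created in the four balance laws are $\Delta^2g_1$,
$\Delta^2g_s$, $\Delta^2g_v$ and $\Delta^2g_{\mathsf e}+\Div(\Lambda\psi\bar v)$, where
$\Lambda=c_p\hat Z^{\gamma-1}$.

With $\Theta=\Delta\Psi$, put
\begin{gather*}
V=\Lambda\nabla(\bar v\cdot\nabla\Theta)-(\nabla\Lambda\cdot\nabla\Theta)\bar v
+(\bar v\cdot\nabla\Lambda)\nabla\Theta,\\
M=(\partial_tg_1+\Div g_v)\I-\nabla g_v-(\nabla g_v)^T.
\end{gather*}
The field $\Lambda\psi\bar v-V$ is the divergence of the antisymmetric tensor
$\Lambda(\bar v\otimes\nabla\Theta-\nabla\Theta\otimes\bar v)$, so it is divergence free.
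We have $V=O(1/k)$ because $\bar v\cdot\xi=0$. Also
$\Div M=\nabla\partial_tg_1-\Delta g_v$. All four errors are therefore cancelled by adding
\[
-\nabla\Delta g_1,\qquad-\nabla\Delta g_s,\qquad\Delta M,\qquad
-\nabla\big(\Delta g_{\mathsf e}+\tfrac12\partial_t\tr M\big)-V
\]
to $m$, $J$, $K$, $Q$, respectively, and nothing to $\vr,S,Z,H$. These corrections are
$O(1/k)$. The vectors $\tilde\mu(\mathcal A_i)$ span the space of moments, so a fixed
linear map converts the corrections into increments of the weights.
\end{proof}

\begin{Proposition}\label{CI}
Let $y\in\U[U_0]$ be strict, $\ep_l>0$ and $\mathfrak c\in\R$. There is a weak solution
$U$ with data $U_0$, which is an entropy solution on $(0,\infty)$, such that
\begin{enumerate}
\item[(i)] $s(t,x)\in\mathfrak c+\mathbb Q$ for every $t>0$ and a.a.\ $x$;
\item[(ii)] the total entropy is strictly increasing;
\item[(iii)] $\int_l^{l+1}\|U-U_y\|_X\dt\le2\ep_l$ for $l=0,1,\dots$
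\end{enumerate}
The state $U(t)$ is a Borel function of $(t,U_0,y,(\ep_l),\mathfrak c)$.
\end{Proposition}

\begin{proof}
We work with $z_\alpha=\theta_\alpha w_\alpha$, so that $\sum_\alpha z_\alpha=\hat Z$. Let
$z^1$ be given by the weights constructed above. Fix a sequence
$(i_j,\alpha_j,\beta_j,\chi_j)$ with $\alpha_j\ne\beta_j$ in $\mathcal A_{i_j}$,
$\chi_j\in C_c^\infty(I_{i_j}\times\Omega)$ and $0\le\chi_j\le1$. We require that each
triple $(i,\alpha,\beta)$ occurs infinitely often with $\chi_j=1$ on any given compact
subset of $I_i\times\Omega$. Fix also a positive continuous function $\eta$ with
$\eta(0+)=0$ and $\int_l^{l+1}\eta\le\ep_l$.

Given $z^j$, define $z^{j+1}$ by Lemma \ref{wave} with the amplitude
\[
a_j=\chi_j\,z^j_{\alpha_j}z^j_{\beta_j}/\hat Z.
\]
On $\supp\chi_j$ we have $a_j<\min(z^j_{\alpha_j},z^j_{\beta_j})$, so \eqref{pattern}
persists for large $k$. By the Riemann--Lebesgue lemma, which holds uniformly in $t$, we
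may take $k$ so large that, at all times,
\begin{equation}\label{orth}
\Big|\int_\Omega(z^{j+1}-z^j)\cdot z^h\dx\Big|\le2^{-j}\quad(h\le j),\qquad
\|z^{j+1}-z^j\|_{L^2}^2\ge\|a_j\|_{L^2}^2-2^{-j},
\end{equation}
and that the state changes by at most $2^{-j}\eta(t)$ in $X$.

Put $n_j(t)=\|z^j(t)\|^2_{L^2}\le\|\hat Z(t)\|_{L^2}^2$. By \eqref{orth},
\begin{equation}\label{mart}
n_{j+1}\ge n_j+\|a_j\|^2_{L^2}-3\cdot2^{-j},\qquad
\|z^h-z^j\|_{L^2}^2\le n_h-n_j+4\cdot2^{-j}\quad(h>j).
\end{equation}
Hence, for every $t>0$, the sequence $z^j(t)$ converges in $L^2$ to some $z(t)$, and
$a_j(t)\to0$ in $L^2$. It follows that $z_\alpha z_\beta=0$ a.e.\ in $\Omega$ whenever
$\alpha\ne\beta$. The limit is thus a pure state with $(u,s)\in\mathcal A$ and
$\vr=\hat Z/\theta(s)$. On each compact time interval $(u,s)$ takes finitely many values.

The continuous functions $n_j-6\cdot2^{-j}$ increase to the continuous function
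$\|\hat Z\|^2_{L^2}$. By Dini's theorem and \eqref{mart}, $z^j\to z$ in
$C_{\rm loc}((0,\infty);L^2)$.

Each increment has compact support in $\Omega$. Therefore \eqref{lin} passes to the limit
in the weak form, boundary conditions included, and the total energy equals $E$ for all
$t>0$. As $t\to0$ we have $U(t)\to U_y(0+)$, where $S(0+)\ge S_0$. The fluxes of mass,
momentum and entropy are bounded in $L^\infty_tL^1_x$, so the weak formulation extends to
$t=0$. Claims (ii) and (iii) follow from Proposition \ref{smooth}\,(iii).

The lengths of the $\mathcal A_i$, and the frequencies $k$, can be taken as the least
integers that satisfy the Borel conditions stated above. All other operations are
explicit. This gives measurability.
\end{proof}

\subsection{Density of weak solutions}

\begin{Theorem}\label{density}
Let $U_0\in\D$ and $y\in\U[U_0]$. Then $U_y$ is the limit in
$L^1_{\rm loc}([0,\infty);X)$ of weak solutions with data $U_0$ that are entropy solutions
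on $(T(U_0),\infty)$. There is exactly one weak solution if $T(U_0)=\infty$, and there is
a continuum of them otherwise.
\end{Theorem}

\begin{proof}
By Lemmas \ref{wall}, \ref{stab} and \ref{branch} it suffices to consider
$U_0\in\mathcal B$. The solutions $(1-\kappa)y+\kappa y^*$ are strict and tend to $y$ as
$\kappa\to0$. Apply Proposition \ref{CI} to them. Values of $\mathfrak c$ that differ
modulo $\mathbb Q$ give different solutions.
\end{proof}

\section{Semiflow selection}\label{sF}

We measure the entropy production by the functional used in \cite{FL},
\[
\F(y)=\int_0^\infty e^{-t}\sigma_y(t)\dt,\qquad\V(U_0)=\max_{y\in\U[U_0]}\F(y).
\]
By Lemma \ref{wall}, the maximum includes all weak solutions, and all dissipative
solutions if $\Omega$ is convex. We can now state the main result.

\begin{Theorem}[Semiflow of weak solutions]\label{main}
Let $\Omega\subset\R^N$, $N\ge2$, be a smooth bounded domain, and let $\gamma>1$ and
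$\ep>0$. There is a Borel map $\UU:[0,\infty)\times\D\to\D$ such that, for every
$U_0\in\D$:
\begin{itemize}
\item $\UU[\,\cdot\,;U_0]$ is a weak solution with data $U_0$;
\item $\UU[t_1+t_2;U_0]=\UU\big[t_2;\UU[t_1;U_0]\big]$ for all $t_1,t_2\ge0$;
\item $\UU[\,\cdot\,;U_0]$ coincides with every weak solution with data $U_0$ up to the
time $T(U_0)$, and it is an entropy solution on $(T(U_0),\infty)$;
\item $\F(\UU[\,\cdot\,;U_0])\ge\V(U_0)-\ep$.
\end{itemize}
\end{Theorem}

We first build one trajectory from each state in $\mathcal B$. It must be almost optimal
from each of its points, so we consider
\[
D_y(t)=\V(U_y(t))-\F(y(t+\cdot))\ge0.
\]
Continuing $y$ after the time $t'$ by an optimal solution shows that
\begin{equation}\label{bell}
D_y(t')\le e^{t'-t}D_y(t)\qquad(t\le t').
\end{equation}

\begin{Lemma}\label{family}
For $U\in\mathcal B$ there is a weak solution $\Gamma_U$ with data $U$, which is an entropy
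solution on $(0,\infty)$ and satisfies $D_{\Gamma_U}(t)\le\ep$ for all $t\ge0$. The map
$(U,t)\mapsto\Gamma_U(t)$ is Borel and injective on $\mathcal B\times(0,\infty)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{stab}, $\V$ is upper semicontinuous, and optimal solutions admit a Borel
selector. Also $0\le\V\le C(1+E)$. Put $\eta=\ep/70$, and take $\kappa\in(0,1)$ with
$\kappa C(1+E)\le\eta$.

\emph{Step 1: a strict, almost optimal solution.} Let $y^{-1}=y^*$ be given by Proposition
\ref{strict}. For $l\ge0$, let $\tilde y^l$ be $y^{l-1}$ continued after the time $l$ by an
optimal solution, and put $y^l=(1-\kappa)\tilde y^l+\kappa y^{l-1}$. Each $y^l$ is strict,
agrees with $y^{l-1}$ up to the time $l$, and satisfies $D_{y^l}(l)\le\eta$. The limit $y$
is strict, and
\[
\V(U_y(l))-\eta\le\F(y^l(l+\cdot))\le\int_0^1e^{-t}\sigma_y(l+t)\dt+e^{-1}\V(U_y(l+1)).
\]
This means that $D_y(l)\le\eta+e^{-1}D_y(l+1)$. As $D_y$ is bounded, $D_y(l)\le2\eta$. By
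\eqref{bell}, $D_y\le6\eta$ everywhere.

\emph{Step 2: the tolerances.} For large $j$, the functions
$\V_j(U)=\sup_{U'\in\D}(\V(U')-j\|U-U'\|_X)$ are $j$--Lipschitz and decrease to $\V$. Let
$j_l$ be the least integer with $\int_l^{l+1}(\V_{j_l}-\V)(U_y)\dt\le\eta$. Take
$\ep_l=c\,2^{-l}\eta/j_l$, with a small constant $c=c(\Omega)$. Any solution $\Gamma$ given
by Proposition \ref{CI} then satisfies
\[
\int_l^{l+1}\V(\Gamma)\dt\le\int_l^{l+1}\V(U_y)\dt+2\eta,\qquad
\sup_{t\ge0}|\F(\Gamma(t+\cdot))-\F(y(t+\cdot))|\le\eta.
\]
Thus $D_\Gamma(0)\le7\eta$ and $\int_l^{l+1}D_\Gamma\dt\le9\eta$. By \eqref{bell},
$D_\Gamma\le9e^2\eta\le\ep$ everywhere.

\emph{Step 3: the label.} Take a Borel injection of $\D$ into $\{0,1\}^{\mathbb N}$, and
repeat each digit infinitely often according to a fixed rule. This produces sequences
$(a_k(U))$, any two of which differ in infinitely many places. Put
$\mathfrak c(U)=\sum_ka_k(U)2^{-k!}$. By Liouville's argument,
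$\mathfrak c(U)-\mathfrak c(U')$ is irrational for $U\ne U'$.

Let $\Gamma_U$ be the solution from Proposition \ref{CI} with $\mathfrak c=\mathfrak c(U)$.
Suppose that $\Gamma_U(t)=\Gamma_{U'}(t')$ with $t,t'>0$. Property (i) of that proposition
gives $U=U'$, and property (ii) then gives $t=t'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal W=\{\Gamma_U(t)\mid U\in\mathcal B,\ t>0\}$. By the Lusin--Souslin theorem
\cite[Theorem 15.1 and Corollary 15.2]{K}, $\mathcal W$ is Borel, and so is the inverse of
$(U,t)\mapsto\Gamma_U(t)$.

Let $y\in\U[U_0]$ be a Borel selector. For $t\le T=T(U_0)$ set $\UU[t;U_0]=U_y(t)$. This is
jointly Borel, being the limit of the averages of $U_y$ over $(t-1/j,t)$ for $t>0$. If
$T<\infty$, then $U_*=U_y(T)$ belongs to $\mathcal B$ by Lemma \ref{branch}. For $t>0$ we
then set
\[
\UU[T+t;U_0]=\begin{cases}
\Gamma_{U'}(t'+t)&\text{if }U_*=\Gamma_{U'}(t')\in\mathcal W,\\
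\Gamma_{U_*}(t)&\text{if }U_*\notin\mathcal W.
\end{cases}
\]
The map $\UU$ is Borel. The first and third claims follow from Lemmas \ref{stab},
\ref{branch} and \ref{family}. All relaxed solutions agree up to the time $T$. Hence
$\V(U_0)-\F(\UU[\,\cdot\,;U_0])$ vanishes if $T=\infty$, and otherwise it equals $e^{-T}$
times a value of some $D_\Gamma$. This proves the last claim.

It remains to check the semiflow property. We first observe that
\begin{equation}\label{follow}
\UU[t;\Gamma_{U'}(t')]=\Gamma_{U'}(t'+t)\qquad(U'\in\mathcal B,\ t'>0,\ t\ge0).
\end{equation}
Indeed, $\Gamma_{U'}(t'+\cdot)$ is a relaxed solution, so the two sides agree up to the
branching time of $\Gamma_{U'}(t')$. The state reached at that time lies in $\mathcal W$,
and the two sides agree afterwards by definition.

If $t_1\le T$, then by Lemma \ref{branch} the state $\UU[t_1;U_0]$ has the branching time
$T-t_1$ and leads to the same $U_*$. The semiflow identity follows. If $t_1>T$, then
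$\UU[t_1;U_0]\in\mathcal W$, and the identity follows from \eqref{follow}.
\end{proof}

\section{Concluding discussion}\label{sD}

\subsection{The size of the branching time}

For $N=2,3$, the weak--strong uniqueness principle \cite[Proposition 3.3]{BFH} and Theorem
\ref{density} show that $T(U_0)$ is at least the life span of the classical solution. In
particular, the semiflow contains the classical solutions and the equilibria.

On the other hand, no entropy is produced before $T(U_0)$, by Lemma \ref{branch}. Hence
$T(U_0)=0$ as soon as some weak solution produces entropy on every interval $(0,t)$, as a
shock does. By Proposition \ref{exist}, the same holds if $\E(U_0)<E$. In both cases the
selected trajectory satisfies the whole system \eqref{euler}--\eqref{entropy} on
$(0,\infty)\times\Omega$.

\subsection{Local energy balance and continuity}

One would like to have \eqref{energy} on $(0,\infty)$ for all data, and continuous
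dependence on the data. Both statements are false. The proof obtains uniqueness from very
fast approximation by smooth solutions, an idea used for incompressible flows by Galeati
\cite{G}.

\begin{Proposition}
Let $\Omega$ be the unit ball in $\R^N$, $N\ge2$.
\begin{enumerate}
\item[(i)] There is $U_0\in\D$, with $\E(U_0)=E$ and with $\vr_0$, $1/\vr_0$, $S_0$
bounded, whose only weak solution has an energy flux that is not locally integrable on any
time interval.
\item[(ii)] No map that assigns a weak solution to each datum is continuous from $\D$ to
$L^1_{\rm loc}([0,\infty);X)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $r=(x_1^2+x_2^2)^{1/2}$. For $\omega\in L^2(\R)$ supported in $[1/4,1/2]$, put
\[
u=\omega(r)(-x_2,x_1,0,\dots,0),\qquad
\vr=\exp\Big(-\int_r^1\omega^2(\tau)\tau\dd\tau\Big),\qquad S=-\vr\log\vr.
\]
Then $p=\vr$. With $E=\E$, these fields define a stationary weak solution $U^\omega$.

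Let $\bar\omega$ be smooth, with fields $\bar u,\bar\vr$, and put $g=c_p+\log\bar\vr$. For
any relaxed solution $y$ consider the relative energy
\[
\mathcal H(t)=E-\int_\Omega\Big[m\cdot\bar u+\Big(g-\frac{|\bar u|^2}2\Big)\vr+S-\bar\vr\Big]\dx.
\]
The function $g\vr+S-\bar\vr$ is a tangent plane of the convex function $c_vp(\vr,S)$.
Therefore $\mathcal H\ge\mathfrak d_y$ and $\mathcal H\ge\frac12\int_{\Ob}\tr K^{\bar u}$.
We have $\Div\bar u=0$, $\bar u\cdot\nabla|\bar u|^2=0$ and
$\nabla g=-(\bar u\cdot\nabla)\bar u$. Testing \eqref{relax} thus yields
\[
\mathcal H(t)\le\mathcal H(0)-\int_0^t\!\!\int_{\Ob}K^{\bar u}:\nabla\bar u.
\]
Since $K^{\bar u}\ge0$, Gr\"onwall's lemma gives
\begin{equation}\label{gron}
\mathfrak d_y(t)\le\mathcal H(0)\exp\big(Ct\|\nabla\bar u\|_{L^\infty}\big).
\end{equation}
For the datum $U^\omega$, we have $\mathcal H(0)\to0$ as $\omega\to\bar\omega$ in $L^2$.

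(i) Take smooth functions $\phi_j$ with disjoint supports in $[1/4,1/2]$ and
$\|\phi_j\|_{L^3}=1$, and let $\omega=\sum_j\phi_j$. Their $L^2$ norms can be chosen
successively so small that, for $\bar\omega=\sum_{j\le k}\phi_j$, the right--hand side of
\eqref{gron} is at most $1/k$ for $t\le k$. Then $T(U^\omega)=\infty$, so the stationary
solution is the only one. Its energy flux has modulus at least
$\vr|u|^3/2\notin L^1_{\rm loc}(\Omega)$.

(ii) Let $\omega_k(r)=\phi_1(r)\sin(kr)$. By \eqref{gron}, the only weak solution with data
$U^{\omega_k}$ is the stationary one. These data converge in $\D$ to a state with $m=0$ and
$\E<E$. The constant trajectory at this state is not a weak solution.
\end{proof}

\subsection{Remaining questions}

We do not know whether Theorem \ref{main} holds with $\ep=0$, or for $N=1$, where Lemma
\ref{wave} fails. For bounded data, we do not know whether \eqref{energy} holds before the
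branching time, or whether the energy flux can be made integrable as $t\downarrow T(U_0)$.
Finally, our solutions satisfy \eqref{entropy} and the lower bound on $s$, as required in
\cite[Definition 3.2]{BFH}, but we make no claim about renormalized forms of
\eqref{entropy}.

\end{document}
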